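\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\SM}{\mathbb{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{q}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\title{Quiver mutation loops and fusion rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

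\begin{abstract}
Cecotti, Neitzke and Vafa predicted that the fixed points of the mutation
loop of a square product of Dynkin quivers realize a Verlinde algebra. For
every pair of $ADE$ diagrams, and more generally for every Zamolodchikov
periodic quiver, we realize the cluster variables as modules over a unitary
rational vertex operator algebra, so that the exchange relations become
fusion rules. We prove a fermionic formula for fusion multiplicities and
determine all relations among these modules. Every nowhere vanishing fixed
point comes from a column of the modular $S$-matrix.
\end{abstract}

\maketitle

\section{Introduction}

A quiver mutation loop $\gamma$ carries classical and quantum data. It acts
birationally on cluster variables, and its fixed points form the solution
set of a system of algebraic equations. It also has a partition $q$-series
$Z(\gamma)$, defined by Kato and Terashima \cite{KT}. For the square product
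$Q\square Q'$ of two Dynkin quivers they found that $Z(\gamma)$ is the
fermionic sum with matrix $C_Q\otimes C_{Q'}^{-1}$, which looks like a
character of a rational conformal field theory.

A rational theory has more structure than its characters: its modules form
a modular tensor category. Does the quiver know the fusion rules? Cecotti,
Neitzke and Vafa \cite[\S9.3]{CNV} predicted that it does. They proposed that
line operators, evaluated at the fixed points, realize the Verlinde algebra.

The purpose of this paper is to prove the following form of this prediction
for all pairs of $ADE$ diagrams (Theorem \ref{thm:main}). We construct a
unitary rational vertex operator algebra $W$, with a module $X_v$ and a
simple current $J_v$ for each vertex $v$. The series $Z(\gamma)$ is the sum
of the characters of the simple currents generated by the $J_v$. The
exchange relation at $v$ becomes the fusion rule
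\begin{equation*}
 X_v\boxtimes X_v\;\cong\;\mathop{\boxtimes}_{u\to v}X_u\ \oplus\
 J_v\boxtimes\mathop{\boxtimes}_{v\to u}X_u ,
\end{equation*}
where the arrows are taken at the moment when $v$ is mutated. A polynomial in
the $X_v$ and $J_v$ vanishes in the fusion ring exactly when its product with
$\prod_vX_v$ lies in the ideal of these relations. The key step is a formula
for fusion multiplicities as sums of products of binomial coefficients. The
proof is uniform, and it covers all Zamolodchikov periodic quivers.

Every irreducible $W$-module is a summand of a product of the $X_v$. We do
not prove in general that the $X_v$ and $J_v$ generate the whole fusion ring
\emph{as a ring}; we reduce this to a finite computation for each quiver.

The paper is organized as follows. Section \ref{sec:BG} fixes notation and
lists the results we quote. Section \ref{sec:F} introduces the fixed point
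ring, gives two examples and states the main theorem. Sections
\ref{sec:P} and \ref{sec:rat} prepare the algebra $W$. In Section
\ref{sec:I} we show that adding linear terms to $Z(\gamma)$ corresponds to
taking fusion products. In Section \ref{sec:II} we prove the fermionic formula
and deduce the main theorem.

When one diagram has type $A$, our equations are level restricted
$Q$-systems \cite{KNS}. Their relation to fusion rings of affine Lie
algebras is studied in \cite{Le,LLP}, and the corresponding fermionic forms
appear in \cite{HKOTY}. To our knowledge no fusion category was known to
solve these equations for two exceptional diagrams. The relation between
fixed points, determinants and $S$-matrices is expected in three-dimensional
gauge theory \cite{GKS}; see \cite{IT} for an index of mutation loops in this
spirit. We borrow the functional model of principal subspaces \cite{SF},
their duality \cite{Ka}, the degeneration of fusion products \cite{FL}, and the
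use of functional models to bound coinvariants \cite{FJKLM}. Tensor
products of root lattices were used to bosonize parafermions in \cite{DHS};
see \cite{JL} for level-rank duality in type $A$.

\section{Backgrounds}\label{sec:BG}

\subsection{Quivers and commuting Cartan matrices}

Let $\Gamma$ and $\Delta$ be two graphs on a finite set $I$, each a disjoint
union of $ADE$ diagrams, with Cartan matrices $A$ and $B$. We assume
throughout that $\Gamma$ and $\Delta$ have no common edge and that $AB=BA$.
Then $K=A^{-1}B$ is symmetric and positive definite. Recall that $A$, $B$ and
their principal submatrices have inverses with nonnegative entries.

If $\Gamma\cup\Delta$ is bipartite, orient the edges of $\Gamma$ from white
to black and those of $\Delta$ from black to white. Mutating all black and
then all white vertices gives a mutation loop $\gamma$. The quivers obtained
in this way are exactly the Zamolodchikov periodic bipartite recurrent
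quivers \cite{GP}, and they are listed in \cite{St}. The rules of \cite{KT}
read $k=As$ and $k^\vee=Bs$, so that
\begin{equation}\label{eq:Z}
 Z(\gamma)=\sum_{k\in\N^I}\frac{q^{\frac12k^TKk}}{(q)_k},\qquad
 (q)_k=\prod_v\prod_{i=1}^{k_v}(1-q^i).
\end{equation}
The square product $Q\square Q'$ is the case $A=\id\otimes C_{Q'}$,
$B=C_Q\otimes\id$. Bipartiteness is not used below.

\begin{lemma}\label{lem:graph}
No edge of $\Delta$ joins two vertices of one component of $\Gamma$, and
vice versa.
\end{lemma}
\begin{proof}
Otherwise choose such an edge $\{u,w\}$ whose ends have minimal
$\Gamma$-distance $d\geq2$. Let $u'$ be the $\Gamma$-neighbor of $u$ towards
$w$. The adjacency matrices commute, so there is a $\Delta$-edge $\{u',w'\}$
with $w'$ a $\Gamma$-neighbor of $w$. Its ends have distance $d-2$ or $d$,
hence $d$. Thus the geodesic from $u$ to $w$ has moved one step forward.
Repeating this gives an infinite path without backtracking in a finite
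tree, which is absurd.
\end{proof}

\subsection{Lattice vertex algebras}

Equip $\Z^I$, with standard basis $\delta_v$, with the form
$(\mu,\nu)=\mu^T(AB)^{-1}\nu$. Put
\begin{equation*}
 a_v=B\delta_v,\qquad b_v=A\delta_v,\qquad e_v=AB\delta_v .
\end{equation*}
Then $(a_u,b_v)=\delta_{uv}$, $(a_u,a_v)=K_{uv}$, $(\mu,e_v)=\mu_v$ and
$(e_v,e_v)=4$. So $L=\bigoplus\Z e_v$ is a positive definite even lattice with
dual $\Z^I$. Let $M(1)$ be the Fock space of $\h=\C^I$, and let
\begin{equation*}
 V=\bigoplus_{\mu\in\Z^I}V[\mu],\qquad V[\mu]=M(1)\,e^\mu .
\end{equation*}
This is the sum of the irreducible modules $V_{L+\mu}$ of the lattice
algebra $V_L$. We call $\mu$ the \emph{charge} and the eigenvalue of $L_0$
the \emph{weight}. Unless stated otherwise, vectors and subspaces of $V$ are
homogeneous for the weight and for the coset of the charge modulo $L$. We
write $\ch=\operatorname{tr}q^{L_0}$.

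We use the standard intertwining operators $Y(u,z)=\sum u_nz^{-n-1}$ on $V$
\cite[Chapter 12]{DL}. On $V[\mu]\otimes V[\nu]$ the map $Y$ is a nonzero
multiple of the Heisenberg vertex operator. Commutativity, skew-symmetry and
associativity hold up to nonzero scalars which depend only on the cosets
involved. We say that $u$ and $w$ \emph{commute} if $Y(u,z)w\in V[[z]]$. This
relation is symmetric, and it implies
\begin{equation}\label{eq:comm}
 Y(u,x)Y(w,y)\xi=c\,Y(w,y)Y(u,x)\xi ,
\end{equation}
where $c\neq0$ depends only on the cosets of $u,w,\xi$, and $c=1$ if
$u\in V_L$. We write $U\cdot\xi$ for the span of all $u_n\xi$ with $u\in U$.

The algebra $V_L$ and its modules are unitary \cite{DLin}. The antilinear PCT
operator $\theta$ extends to $V$. It sends $V[\mu]$ to $V[-\mu]$, intertwines
the action of $V_L$, and respects $Y$ up to scalars of the above kind.
Normalize $e^{e_v}$ to have norm one, take $e^{-e_v}=\theta e^{e_v}$, and put
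\begin{equation*}
 \sigma_v^\pm=\tfrac1{16}e_v(-1)^2\vac\pm\tfrac14\bigl(e^{e_v}+e^{-e_v}\bigr).
\end{equation*}
These are commuting Virasoro vectors of central charge $\frac12$, fixed by
$\theta$, whose sum is the Heisenberg conformal vector of $\C e_v$ \cite{DMZ}.

\begin{lemma}\label{lem:reg}
Let $D=x_0$ with $x\in V_L$. If $Du=L_{-1}u$ and $Dw=0$, then $u$ and $w$
commute.
\end{lemma}
\begin{proof}
We have $\partial_zY(u,z)w=Y(Du,z)w=D\,Y(u,z)w$. Hence the lowest power of
$z$ in $Y(u,z)w$ is $z^0$, and the other exponents differ from it by integers.
\end{proof}

Fix a \emph{height}: a real linear function $\hgt$ which is injective on
$\Z^I$ and positive on every $e_v$. It is then positive on $a_v$, $b_v$ and
$\delta_v$. The \emph{top term} $\bar u$ of a vector $u\ne0$ is its component
whose charge has the largest height. For a subspace $U$ let $\gr U$ be the
span of its top terms. Weight spaces are finite dimensional, so
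$\ch\gr U=\ch U$. Note that $u_nw=\bar u_n\bar w+(\text{terms of smaller
height})$.

\subsection{Rational vertex operator algebras}

We quote the following results.
\begin{itemize}
\item[(R1)] A vertex subalgebra $U$ of a lattice algebra which is stable under
 $\theta$ and $L_1$ is a simple unitary vertex operator algebra. Its conformal
 vector is the orthogonal projection of the ambient one and is killed by
 $L_1$. On $U$ one has $L_n^U=L_n$ for $n=0,\pm1$ \cite[\S5.4]{CKLW}.
\item[(R2)] Let a finite abelian group act on a simple $C_2$-cofinite vertex
 operator algebra of CFT type. Then the fixed subalgebra is $C_2$-cofinite
 \cite{Mi}, and the eigenspaces are irreducible modules over it \cite{DM}.
\item[(R3)] If $U$ is as in (R1) and $C_2$-cofinite, then $U$ is rational.
 Each irreducible $U$-module occurs in an irreducible module of the lattice
 algebra, and all except $U$ have positive lowest weight. This is
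 \cite[Theorem 43]{Rat1}, a recent preprint building on \cite{Mc}; see also
 \cite{Rat2}.
\item[(R4)] For such $U$ the modules form a modular tensor category, and the
 Verlinde formula holds \cite{Hu}. Let $R_0=U,R_1,\dots$ be the irreducible
 modules, $K_0(U)$ the fusion ring, and $\SM$ the modular $S$-matrix. The
 homomorphisms $K_0(U)\to\C$ are the maps
 $\chi_i:[R_j]\mapsto\SM_{ji}/\SM_{0i}$, and they separate elements. The
 multiplicity of $U$ in $M$ is $\sum_i\SM_{0i}^2\chi_i(M)$. Moreover
 $\SM_{0i}>0$ and $|\chi_i(M)|\le\chi_0(M)=\lim_{q\to1^-}\ch M/\ch U$
 \cite{DJX}.
\end{itemize}

\section{Fixed point rings and their examples}\label{sec:F}

\subsection{Definition of the fixed point ring}

Put $G=\Z^I/A\Z^I$. In the group ring $\Z[G]$ write $J_v$ for the class of
$\delta_v$ and $J^\kappa$ for $\kappa\in G$. In the polynomial ring
$\Z[G][X]=\Z[G][X_v:v\in I]$ consider
\begin{equation}\label{eq:f}
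 f_v=X_v^2-\prod_{u\sim_\Gamma v}X_u-J_v\prod_{u\sim_\Delta v}X_u,
 \qquad \pi=\prod_vX_v .
\end{equation}
The equation $f_v=0$ says that mutation at $v$, with coefficient $J_v$, does
not change the cluster variable. Let $\cR=\Z[G][X]/(f_v:v\in I)$. We call
\begin{equation*}
 \cF=\cR/\{g\in\cR:\pi g=0\}
\end{equation*}
the \emph{fixed point ring}. It agrees with $\cR$ where $\pi\neq0$.

A \emph{fixed point} is a homomorphism $\zeta:\cR\to\C$. If $\zeta(\pi)\ne0$,
put
\begin{equation}\label{eq:D}
 t_v=\prod_u\zeta(X_u)^{-A_{uv}},\qquad
 D(\zeta)=\det A\cdot\det\bigl(\diag(t)A+\diag(1-t)B\bigr).
\end{equation}
For $\zeta(J_v)=1$ and $\zeta(X_v)>0$, the equations $f_v=0$ become Nahm's
equations $1-t_v=\prod_ut_u^{K_{uv}}$. These have a unique solution in
$(0,1)^I$ \cite{VZ}, so there is a unique \emph{positive} fixed point
$\zeta_+$.

\subsection{Example 1 --- a single vertex}

Here $A=B=2$ and $Z(\gamma)=\sum q^{k^2/2}/(q)_k$. The ring
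$\cR=\Z[J,X]/(J^2-1,\,X^2-1-J)$ has rank four. The annihilator of $X$ is
spanned by $(J-1)X$. So $\cF$ has basis $1,J,X$, with
\begin{equation*}
 J^2=1,\qquad JX=X,\qquad X^2=1+J .
\end{equation*}
These are the fusion rules of the Ising model. The relation $JX=X$ is
invisible in $\cR$. We have $\zeta_+(X)=\sqrt2$ and $D(\zeta_+)=4=1+1+2$.

\subsection{Example 2 --- the quiver $E_6\square E_6$}

Label the vertices of a long leg of $E_6$ by $1,2$, the trivalent vertex by
$3$, and the short leg by $4$. By symmetry, $\zeta_+$ is given by ten numbers
$X_{ij}=X_{ji}$. Put $u=8+6\sqrt2$, $y=52+36\sqrt2$ and $w=240+168\sqrt2$.
Substitution in \eqref{eq:f} verifies that
\begin{gather*}
 X_{11}=2u,\quad X_{12}=2u^2,\quad X_{13}=u(u^2+y),\quad X_{14}=y,\quad
 X_{22}=2u^2(u^2-y),\\
 X_{23}=u^2(u^2-y)^2,\quad X_{24}=y^2-X_{13},\quad X_{33}=wX_{23},\quad
 X_{34}=\tfrac12w^2,\quad X_{44}=w .
\end{gather*}
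By the theorem below, these are quantum dimensions in a modular tensor
category.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
There are a unitary, rational, $C_2$-cofinite vertex operator algebra $W$
and a ring homomorphism $\Z[G][X]\to K_0(W)$ with the following properties.
Each $X_v$ goes to the class of a module. The $J^\kappa$ go to distinct simple
currents, whose characters add up to $Z(\gamma)$. Moreover:
\begin{itemize}
\item[(i)] For $\lambda\in\N^I$, the multiplicity of $J^\kappa$ in
 $X^\lambda=\prod_vX_v^{\lambda_v}$ is
 \begin{equation}\label{eq:ferm}
  \sum_{\substack{p,k\in\N^I,\ k\in\kappa\\ Ap+Bk=\lambda}}\
  \prod_{v}\binom{p_v+k_v}{k_v}.
 \end{equation}
\item[(ii)] The homomorphism induces an embedding $\cF\hookrightarrow K_0(W)$.
 Every irreducible $W$-module is a summand of some $X^\lambda$.
\item[(iii)] Every fixed point $\zeta$ with $\zeta(\pi)\neq0$ has
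 $D(\zeta)\ne0$ and is the restriction of some $\chi_i$. We have
 \begin{equation*}
  \sum_{i:\ \chi_i|_{\cF}=\zeta}\SM_{0i}^2=\frac1{D(\zeta)} .
 \end{equation*}
 For $\zeta=\zeta_+$ only $i=0$ occurs. Thus $\zeta_+(X_v)$ is the quantum
 dimension of $X_v$, and $D(\zeta_+)$ is the global dimension of the category.
\item[(iv)] $\cF=K_0(W)$ if and only if the abelian group $\cR/\pi\cR$ is
 torsion free.
\end{itemize}
\end{theorem}

The sum \eqref{eq:ferm} is finite because $\hgt a_v$ and $\hgt b_v$ are
positive.

\section{Principal subspaces and their deformations}\label{sec:P}

\subsection{Principal subspaces}

Put
\begin{equation*}
 H_v(x)=\exp\Bigl(\sum_{n\geq1}a_v(-n)\frac{x^n}n\Bigr)
 =1+\sum_{n\geq1}h_{v,n}x^n .
\end{equation*}
Then $M(1)$ is the polynomial ring in the $h_{v,n}$. For $k\in\N^I$ take
$k_v$ variables $x_{v,i}$ of color $v$, and put
$H_k(x)=\prod_{v,i}H_v(x_{v,i})$. Let $P(\mu)_k\subset V[\mu+Bk]$ be the span
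of the coefficients of $H_k(x)e^{\mu+Bk}$. It consists of the vectors
$g\,e^{\mu+Bk}$ such that $g$ has degree at most $k_v$ in
$h_{v,1},h_{v,2},\dots$ for each $v$. Therefore
\begin{equation}\label{eq:chP}
 \ch P(\mu)_k=q^{\frac12(\mu+Bk,\,\mu+Bk)}/(q)_k .
\end{equation}
Evaluation on $H_k(x)e^{\mu+Bk}$ identifies the graded dual of $P(\mu)_k$
with the polynomials $f(x)$ which are symmetric in each color. We write
$\deg_vf$ for the degree in one variable of color $v$.

Put $P(\mu)=\bigoplus_kP(\mu)_k$, and let $P^\kappa(\mu)$ be the part with
$k\in\kappa$. Define $H'_p(y)$ and $P'(\mu)_p\subset V[\mu+Ap]$ in the same
way, with $b_v$ in place of $a_v$. Up to nonzero constants, the vertex
operator formula gives
\begin{align}
 &Y\bigl(H_k(x)e^{Bk},z\bigr)H_l(x')e^{\mu+Bl}\label{eq:aa}\\
 &\quad=\prod(z+x_{v,i})^{(a_v,\mu)}\prod(z+x_{v,i}-x'_{u,j})^{K_{vu}}\,
   H_k(z+x)H_l(x')e^{\mu+B(k+l)},\notag\\
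 &Y\bigl(H'_p(y)e^{Ap},z\bigr)H_k(x)e^{\mu+Bk}\label{eq:ba}\\
 &\quad=\prod(z+y_{v,j})^{(b_v,\mu)}\prod(z+y_{v,j}-x_{v,i})\,
   H'_p(z+y)H_k(x)e^{\mu+Bk+Ap}.\notag
\end{align}
Both are expanded as power series in $x$, $x'$ and $y$. Part (b) of the next
lemma is a form of the duality in \cite{Ka}.

\begin{lemma}\label{lem:P}
(a) The vectors $u_nw$ with $u\in P(0)_k$, $w\in P(\mu)_l$ span $P(\mu)_{k+l}$.

(b) Let $k\in\Z^I$ and $\xi\in V[\mu+Bk]$. Then $\xi\in P(\mu)$ if and only
if $Y(e^{b_v},y)\xi\in y^{(b_v,\mu)}V[[y]]$ for all $v$.
\end{lemma}
\begin{proof}
Part (a) holds because the scalar factor in \eqref{eq:aa} is invertible.

For (b), write $\xi=g\,e^{\mu+Bk}$. The operator $Y(e^{b_v},y)$ substitutes
$h_{v,n}-h_{v,n-1}/y$ for $h_{v,n}$, where $h_{v,0}=1$. It then multiplies by
$y^{(b_v,\mu)+k_v}$ and by an invertible power series. Suppose $g$ has
degree $d$ in the $h_{v,n}$. The substitution produces a pole of order at
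most $d$. The coefficient of $y^{-d}$ is obtained from the degree $d$ part of
$g$ by $h_{v,n}\mapsto-h_{v,n-1}$, and it is nonzero by homogeneity. So the
condition says that $d\le k_v$.
\end{proof}

\subsection{The Dynkin case}

\begin{lemma}\label{lem:one}
Suppose that $B=2\id$ and $\Gamma$ is connected. For $\kappa\in G$, let
$U^\kappa\subset V_{L+B\kappa}$ be the common kernel of the operators
$(\sigma_v^-)_0$. Then, for all $\lambda\in\N^I$,
\begin{equation*}
 \gr U^\kappa=P^\kappa(0),\qquad
 \gr\bigl(U^\kappa\cdot e^{-\lambda}\bigr)\subset P^\kappa(-\lambda).
\end{equation*}
The same holds with $\sigma_v^+$ in place of $\sigma_v^-$.
\end{lemma}
\begin{proof}
The automorphisms $\exp h(0)$, $h\in\h$, rescale each $V[\mu]$ and rescale
the $e^{e_v}$ independently. Hence the statement does not depend on the sign
or on the normalization of $e^{e_v}$.

Here $b_v=e_v/2$. On the span of $e^{b_v}$ and $e^{-b_v}$ the operator
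$(\sigma_v^+)_1$ has diagonal entries $\frac14$ and eigenvalues $0,\frac12$.
Let $\psi_v=e^{b_v}+c\,e^{-b_v}$ span its kernel. By unitarity
$(\sigma_v^+)_0\psi_v=0$, so $L_{-1}\psi_v=(\sigma_v^-)_0\psi_v$. By Lemma
\ref{lem:reg}, $\psi_v$ commutes with $U^\kappa$. Since $\lambda_v\geq0$, the
condition
\begin{equation*}
 Y(\psi_v,y)\xi\in y^{-\lambda_v/2}V[[y]]
\end{equation*}
holds for $\xi=e^{-\lambda}$. By \eqref{eq:comm} it holds for all
$\xi\in U^\kappa\cdot e^{-\lambda}$. Taking top terms and using Lemma
\ref{lem:P}(b) proves the second assertion. For $\lambda=0$ it gives
$\gr U^\kappa\subset P^\kappa(0)$.

It remains to bound $\ch U^\kappa$ from below. Let $\mathfrak g$ be the
simple Lie algebra of type $\Gamma$, with root lattice $R$, and regard
$\kappa$ as a coset of $R$ in the weight lattice. The affine algebra
$\widehat{\mathfrak g}$ acts diagonally, with level two, on the tensor product
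of the level one modules $V_\kappa\otimes V_{-\kappa}$. The vectors killed by
all nonnegative modes of the diagonal Heisenberg algebra form the lattice
module with charges $(\beta,-\beta)$, $\beta\in\kappa$. This is
$V_{L+B\kappa}$. For the $\mathfrak{sl}_2$ at the vertex $v$, the Sugawara
vector minus the Heisenberg vector is $\sigma_v^-$, for a suitable
normalization. Hence $U^\kappa$ contains all $\mathfrak g[t]$-invariant vectors.

By the Weyl--Kac formula, the character of these invariants is the left side
of
\begin{equation}\label{eq:CF}
 \frac1{(q)_\infty^{|I|}}\,\mathrm{CT}\Bigl(\vartheta_\kappa\,
 \vartheta_{-\kappa}\prod_{\alpha>0}(e^{-\alpha};q)_\infty
 (qe^{\alpha};q)_\infty\Bigr)
 =\sum_{k\in\kappa\cap\N^I}\frac{q^{k^TA^{-1}k}}{(q)_k}.
\end{equation}
Here $\vartheta_\kappa=\sum_{\beta\in\kappa}q^{|\beta|^2/2}e^\beta$, roots have
squared length two, and CT is the constant term. The identity \eqref{eq:CF}
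is due to Cherednik and Feigin \cite{CF}; it is the case of two factors in
their expansion of products of theta functions in $q$-Hermite polynomials.
Its right side is $\ch P^\kappa(0)$.
\end{proof}

\subsection{The general case}

For $S\subset I$ let $\h_S$ be the span of the $e_v$, $v\in S$. Let $S$ be a
component of $\Gamma$. By Lemma \ref{lem:graph},
\begin{equation*}
 (e_u,e_v)=2A_{uv},\qquad a_u\in\h_S,\qquad (a_u,e_v)=2\delta_{uv}
 \qquad(u,v\in S).
\end{equation*}
So Lemma \ref{lem:one} applies to the part of $V$ with oscillators in $\h_S$
and charges in $\sum_{v\in S}\Z a_v$. Let $U_S$ be the common kernel there of
the $(\sigma_v^-)_0$, $v\in S$. For a component $T$ of $\Delta$, define $U'_T$
in the same way, using $b_v$ and the \emph{opposite} vectors $\sigma_v^+$.
These spaces are stable under $\theta$. They are also stable under $L_0$ and
$L_{\pm1}$, because $L_n-(\sigma_v^\pm)_{n+1}$ commutes with the modes of
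$\sigma_v^\pm$.

By Lemma \ref{lem:one} there are vectors $\Psi_v\in U_S$ and $\Psi'_v\in U'_T$
with top terms $e^{a_v}$ and $e^{b_v}$. The orthogonal projection onto
$\ker L_1$ preserves $U_S$ and every $V[\mu]$, so we may assume $L_1\Psi_v=0$.

\begin{lemma}\label{lem:ST}
Every vector of $U_S$ commutes with every vector of $U'_T$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:graph} the $e_v$ with $v\in S\cap T$ are mutually
orthogonal. Their orthogonal complement $\h^\circ$ in $\h_S$ is spanned by the
$a_u$ with $u\in S\setminus T$. It is orthogonal to $\h_T$, which is spanned
by the $b_w$ with $w\in T$. Let $\omega^\circ$ be the Heisenberg conformal
vector of $\h^\circ$, and put
\begin{equation*}
 D=\Bigl(\omega^\circ+\sum_{v\in S\cap T}\sigma_v^+\Bigr)_0 .
\end{equation*}
Then $D$ kills $U'_T$. On $U_S$ we have
$L_{-1}=D+\sum_{v\in S\cap T}(\sigma_v^-)_0=D$. Apply Lemma \ref{lem:reg}.
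\end{proof}

For $\kappa\in G$, let $W^\kappa\subset V_{L+B\kappa}$ consist of the vectors
which commute with all the $U'_T$. Put
\begin{equation*}
 \cW=\bigoplus_{\kappa\in G}W^\kappa,\qquad W=W^0 .
\end{equation*}
Define $\cW'$ symmetrically, as the space of vectors with charges in $A\Z^I$
which commute with all the $U_S$.

\begin{prop}\label{prop:W}
The space $\cW$ is closed under $Y$ and stable under $\theta$ and $L_1$. We
have $\gr\cW=P(0)$ and $\gr\cW'=P'(0)$, and $\cW$ commutes with $\cW'$. In
particular $\ch\cW=Z(\gamma)$.
\end{prop}
\begin{proof}
Closure under $Y$ follows from \eqref{eq:comm}. Stability follows from that
of the $U'_T$ and from
\begin{equation}\label{eq:L1}
 [L_1,Y(u,z)]=Y\bigl((L_1+2zL_0+z^2L_{-1})u,z\bigr).
\end{equation}
A vector of $\cW$ commutes with all $\Psi'_v$, so its top term commutes with
all $e^{b_v}$. Thus $\gr\cW\subset P(0)$ by Lemma \ref{lem:P}(b).

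By Lemma \ref{lem:ST}, $\cW$ contains the subspace generated from $\vac$ by
the modes of the $\Psi_v$. Since $P(0)_{\delta_v}$ is spanned by the
$L_{-1}^ne^{a_v}$, Lemma \ref{lem:P}(a) shows that the top terms of this
subspace already span $P(0)$. So it equals $\cW$, and $\gr\cW=P(0)$. The same
applies to $\cW'$. As $\cW'$ is generated by the $\Psi'_v$, it commutes with
$\cW$ by \eqref{eq:comm}. The last assertion follows from \eqref{eq:chP}.
\end{proof}

\section{Rationality}\label{sec:rat}

By (R1), $W$ is a simple unitary vertex operator algebra. Write $L_n^W$ for
its Virasoro operators. The operator $L_0-L_0^W$ is self-adjoint on $V$ and
commutes with $W$.

\begin{prop}\label{prop:rat}
The algebra $W$ is $C_2$-cofinite, so (R3) and (R4) apply to it. Each
$W^\kappa$ is an irreducible $W$-module, and $L_n^W=L_n$ on $\cW$ for
$n=0,\pm1$.
\end{prop}
\begin{proof}
We first turn $\cW$ into a vertex operator algebra. Choose an integer $m$
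such that $2m\id-K$ is positive definite, and new vectors $c_v$ with this Gram
matrix. Put $c(k)=\sum k_vc_v$ and $\Lambda=c(A\Z^I)$. The vectors $a_v+c_v$
are mutually orthogonal of squared length $2m$. Together with $L$ they
generate an even lattice $\tilde L\supset L\oplus\Lambda$. By Proposition
\ref{prop:W},
\begin{equation*}
 \cA=\bigoplus_{\kappa\in G}W^\kappa\otimes V_{\Lambda+c(\kappa)}
\end{equation*}
is a subalgebra of $V_{\tilde L}$ to which (R1) applies. Its conformal vector
is that of $W\otimes V_\Lambda$, since the ambient conformal vector lies in
$V_L\otimes V_\Lambda$. This proves the last assertion. The group dual to $G$
acts on $\cA$ with fixed subalgebra $W\otimes V_\Lambda$. So by (R2) it
suffices to show that $\cA$ is $C_2$-cofinite.

Taking top terms in the first factor gives the vertex algebra
\begin{equation*}
 \gr\cA=\bigoplus_{k\in\N^I}P(0)_k\otimes V_{\Lambda+c(k)},
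\end{equation*}
and $C_2(\gr\cA)\subset\gr C_2(\cA)$. We show that $\gr\cA$ is
$C_2$-cofinite. Let $\phi\neq0$ be a functional on a weight space of the
$k$-th summand which vanishes on $C_2(\gr\cA)$. The finitely many modules
$V_{\Lambda+c(k)}$ are $C_2$-cofinite over $V_\Lambda$. Hence
$\phi=\sum_\alpha f_\alpha\otimes\alpha$, where the $f_\alpha$ are symmetric
polynomials and $\alpha$ runs over a finite linearly independent set of
homogeneous functionals. This set can be chosen to depend only on the class
of $k$ in $G$.

Suppose $k_v>0$, and take homogeneous $s\in V_{\Lambda+c_v}$ and
$s'\in V_{\Lambda+c(k)-c_v}$. Apply $Y(e^{a_v}\otimes s,z)$ to
$H_{k-\delta_v}(x)e^{B(k-\delta_v)}\otimes s'$, and then apply $\phi$. By
\eqref{eq:aa} the result is a nonzero multiple of
\begin{equation*}
 \prod(z-x_{u,j})^{K_{vu}}\sum_\alpha f_\alpha(z,x)\,
 z^{\operatorname{wt}\alpha-\operatorname{wt}s-\operatorname{wt}s'}\,
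 \alpha\bigl(Y(s,1)s'\bigr).
\end{equation*}
It contains no positive power of $z$, since $\phi$ kills $C_2(\gr\cA)$.

The functionals vanishing on all $Y(s,1)s'$ form a proper submodule of the
irreducible contragredient module, hence are zero. So finitely many pairs
$(s,s')$, depending only on $v$ and the class of $k$, suffice to isolate each
$f_\alpha$. We obtain a constant $C$, independent of $k$ and $\phi$, with
\begin{equation*}
 (Kk)_v+\deg_vf_\alpha\le C\qquad\text{whenever }k_v>0,\ f_\alpha\neq0 .
\end{equation*}
This gives $k^TKk\le C\sum_vk_v$. As $K$ is positive definite, only finitely
many $k$ occur, and for each of them the degrees of the $f_\alpha$ are bounded.
\end{proof}

\section{Partition $q$-series and fusion rules I --- linear terms}\label{sec:I}

For $\lambda\in\N^I$ and $\kappa\in G$ put
\begin{equation*}
 M_\lambda^\kappa=W^\kappa\cdot e^{-\lambda},\qquad M_\lambda=M_\lambda^0 .
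\end{equation*}
By associativity these are $W$-modules, and
$W^{\kappa'}\cdot M_\lambda^\kappa\subset M_\lambda^{\kappa+\kappa'}$. Note
that $M_0^\kappa=W^\kappa$. Their characters turn out to be partition
$q$-series with a linear term. For $\ell\in\Q^I$ write
\begin{equation*}
 Z^\kappa_\ell=\sum_{k\in\kappa\cap\N^I}
 \frac{q^{\frac12k^TKk+\ell^Tk}}{(q)_k}.
\end{equation*}

\begin{prop}\label{prop:M}
We have $\gr M_\lambda^\kappa=P^\kappa(-\lambda)$. Consequently
$\ch M^\kappa_\lambda=q^{(\lambda,\lambda)/2}Z^\kappa_{-A^{-1}\lambda}$ and
$W^{\kappa'}\cdot M_\lambda^\kappa=M_\lambda^{\kappa+\kappa'}$.
\end{prop}
\begin{proof}
The inclusion $\supset$ follows from Lemma \ref{lem:P}(a). For the converse,
fix $v$ and an exponent $r<-(b_v,\lambda)$. Let $O$ and $\bar O$ be the
coefficients of $y^r$ in $Y(\Psi'_v,y)$ and $Y(e^{b_v},y)$. By Lemma
\ref{lem:P}(b) we must show that $\bar O$ kills $\gr M_\lambda^\kappa$. The
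operator $O$ need not kill $e^{-\lambda}$, so we correct it.

Let $T$ be the component of $\Delta$ containing $v$, and put
$U=U'_T\cap V_{L+b_v}$. The operators coming from $U$ only see the orthogonal
projection of $\lambda$ to $\h_T$, which pairs with $e_u$, $u\in T$, as
$\lambda_u\geq0$. So Lemma \ref{lem:one} gives
$\gr(U\cdot e^{-\lambda})\subset P'(-\lambda)$. By Lemma \ref{lem:P}(a), a top
term of charge $Ap-\lambda$ in this space is also the top term of a
combination of vectors $u_ne^{-\lambda}$, where $u\in U$ has top charge $Ap$.

Since $\bar Oe^{-\lambda}=0$, all charges of $Oe^{-\lambda}\in
U\cdot e^{-\lambda}$ have height less than $\hgt(b_v-\lambda)$. Subtracting top
terms repeatedly, we find $Oe^{-\lambda}=O'e^{-\lambda}$, where $O'$ is a
combination of modes of vectors of $U$ whose charges have height less than
$\hgt b_v$. All these vectors lie in the coset of $\Psi'_v$ and commute with
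$W^\kappa$. So the scalar in \eqref{eq:comm} is the same for all of them, and
$O-O'$ kills $M_\lambda^\kappa$. Taking top terms gives the claim.

The two consequences follow from \eqref{eq:chP} and Lemma \ref{lem:P}(a).
\end{proof}

\begin{lemma}\label{lem:asym}
Let $t\in(0,1)^I$ solve Nahm's equations. Then
$Z_\ell^\kappa/Z_0^0\to\prod_vt_v^{\ell_v}$ as $q\to1^-$.
\end{lemma}
\begin{proof}
For the full sums $Z_\ell=\sum_\kappa Z^\kappa_\ell$, the limit
$Z_\ell/Z_0\to\prod t_v^{\ell_v}$ is contained in \cite[Theorem 2.3]{VZ}. Let
$\mathbb P$ be the probability measure on $\N^I$ proportional to the summand
of $Z_\ell$. Applying the limit to $\ell+\delta_v$ and $\ell+2\delta_v$ shows
that $q^{k_v}\to t_v$ in probability. By Nahm's equations,
\begin{equation*}
 \frac{\mathbb P(k+\delta_v)}{\mathbb P(k)}
 =\frac{q^{(Kk)_v+K_{vv}/2+\ell_v}}{1-q^{k_v+1}}\longrightarrow1
\end{equation*}
in probability. Hence
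$\liminf\bigl(\mathbb P(\kappa+\delta_v)-\mathbb P(\kappa)\bigr)\geq0$ for
all $\kappa$ and $v$. Since $G$ is finite, $\mathbb P(\kappa)\to1/|G|$.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{thm:prod}
The modules $M_\lambda^\kappa$ have finite length, and
$M_\lambda^\kappa\boxtimes M_\mu^{\kappa'}\cong
M_{\lambda+\mu}^{\kappa+\kappa'}$. Every irreducible $W$-module is a summand
of some $M_\lambda$.
\end{theorem}
\begin{proof}
Write $V=\bigoplus_iR_i\otimes E_i$ as a $W$-module. The multiplicity spaces
$E_i$ are graded by $L_0-L_0^W$. For a vector $\xi$ in the graded completion
of $V$, let $\rk_i\xi$ be the rank of its component in the completion of
$R_i\otimes E_i$. If $\xi\in V$, then $\rk_i\xi$ is the multiplicity of $R_i$
in $W\cdot\xi$. In particular $M_\lambda$ has finite length.

By Propositions \ref{prop:rat} and \ref{prop:M}, $Y$ restricts to a surjective
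intertwining operator of $W$-modules from
$W^{\kappa'}\otimes M_\lambda^\kappa$ to $M_\lambda^{\kappa+\kappa'}$. So all
$M_\lambda^\kappa$ have finite length, and, coefficient by coefficient,
\begin{equation}\label{eq:ineq1}
 [W^{\kappa'}][M_\lambda^\kappa]\geq[M_\lambda^{\kappa+\kappa'}].
\end{equation}

Next consider $\xi(z)=z^{-(\lambda,\mu)}Y(e^{-\lambda},z)e^{-\mu}$. Its
homogeneous components are polynomial in $z$, and $\xi(0)$ is a nonzero
multiple of $e^{-\lambda-\mu}$. By semicontinuity of rank,
$\rk_i\xi(z_0)\geq\rk_i\xi(0)$ for generic $z_0\neq0$. Each functional $\phi$
in the graded dual of $E_i$ gives a $P(z_0)$-intertwining map of $W$-modules
\begin{equation*}
 (\id\otimes\phi)\circ Y(\cdot,z_0):\ M_\lambda\otimes M_\mu\to\overline{R_i}.
\end{equation*}
The dimension of the space of such maps is the multiplicity of $R_i$ in
$M_\lambda\boxtimes M_\mu$. Evaluating them on $e^{-\lambda}\otimes e^{-\mu}$
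shows that this multiplicity is at least $\rk_i\xi(z_0)$. Thus
\begin{equation}\label{eq:ineq2}
 [M_\lambda][M_\mu]\geq[M_{\lambda+\mu}].
\end{equation}

On $M_\lambda^\kappa$ the operator $L_0-L_0^W$ only shifts the gradings of
finitely many irreducible summands. So we may compute $\chi_0$ with $L_0$ in
place of $L_0^W$. Proposition \ref{prop:M} and Lemma \ref{lem:asym} give
\begin{equation}\label{eq:qdim}
 \chi_0(M_\lambda^\kappa)=\prod_vt_v^{-(A^{-1}\lambda)_v}.
\end{equation}
Hence $\chi_0$ takes the same value on both sides of \eqref{eq:ineq1}, and
likewise for \eqref{eq:ineq2}. It is positive on irreducible modules, so both
are equalities. This proves the product formula.

Finally, fix a coset $L+\mu$ and a weight $n$. Take $\lambda=m\lambda_0-\mu$,
where $\lambda_0\in L$ has positive entries and $m$ is large. For each of the
finitely many charges $\nu\in L+\mu$ occurring in weight $n$, the vector
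$k=B^{-1}(\nu+\lambda)\in A\Z^I$ has large entries. So $P(-\lambda)_k$
contains the weight $n$ part of $V[\nu]$. Hence $M_\lambda$ contains the
weight $n$ part of $V_{L+\mu}$. Every $R_i$ occurs in $V$ by (R3), so it
occurs in some $M_\lambda$.
\end{proof}

We can now define the homomorphism of Theorem \ref{thm:main} by
\begin{equation}\label{eq:hom}
 \Z[G][X]\longrightarrow K_0(W),\qquad
 J^{-\kappa}X^\lambda\longmapsto[M_\lambda^\kappa].
\end{equation}

\section{Partition $q$-series and fusion rules II --- multiplicities}
\label{sec:II}

\subsection{The fermionic formula}

Let $\Omega_\lambda^\kappa$ be the kernel of $L_0^W$ on $M_\lambda^\kappa$. By
(R3), its dimension is the multiplicity of $W$ in $M_\lambda^\kappa$. It is
graded by $L_0$, and we compute its character.

\begin{theorem}\label{thm:ferm}
For $\lambda\in\N^I$ and $\kappa\in G$,
\begin{equation*}
 \ch\Omega_\lambda^\kappa=
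 \sum_{\substack{p,k\in\N^I,\ k\in\kappa\\ Ap+Bk=\lambda}}
 q^{\frac12p^TK^{-1}p}\prod_v\qbin{p_v+k_v}{k_v}.
\end{equation*}
\end{theorem}
\begin{proof}
Write $M=M_\lambda^\kappa$. Identify the dual $\Omega^*$ of
$\Omega_\lambda^\kappa$ with the functionals $\phi$ on $M$ such that
$\phi\circ L_0^W=0$. By unitarity they also satisfy $\phi\circ L_1^W=0$.

For $k\in\kappa\cap\N^I$, let $M^{\le k}$ consist of the vectors whose charges
have height at most $\hgt(Bk-\lambda)$, and define $M^{<k}$ similarly. Only
finitely many $k$ lie below a given height. By Proposition \ref{prop:M},
$M^{\le k}/M^{<k}=P(-\lambda)_k$. So a functional $\phi\in\Omega^*$ which
vanishes on $M^{<k}$ defines a symmetric polynomial $f(x)$. Let $\Phi_k$ be
the space of these polynomials. Then $\Omega^*\cong\bigoplus_k\Phi_k$ as
graded spaces.

Put $p=A^{-1}(\lambda-Bk)$. A polynomial of degree $d$ in $\Phi_k$ has weight
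$\frac12(Ap,Ap)+d=\frac12p^TK^{-1}p+d$. It therefore suffices to prove the
following: $\Phi_k=0$ unless $p\in\N^I$, and in that case $\Phi_k$ consists of
all symmetric polynomials with $\deg_vf\le p_v$ for every $v$.

\emph{Step 1: integrality.} Suppose $\Phi_k\neq0$. Then there is a vector
$0\ne\eta\in\Omega_\lambda^\kappa$. It is killed by $L_{-1}^W$, while
$L_{-1}^W\Psi_v=L_{-1}\Psi_v$. By Lemma \ref{lem:reg}, $Y(\Psi_v,z)\eta$ is a
power series. It is nonzero, as its top term shows, and its exponents lie in
$(a_v,Bk-\lambda)+\Z=-p_v+\Z$. Hence $p\in\Z^I$.

\emph{Step 2: the upper bound.} Let $\phi\in\Omega^*$, and let
$\xi\in M_\lambda^{\kappa-\delta_v}$ satisfy $L_0^W\xi=r\xi$. Recall that
$\Psi_v$ has $L_0^W$-weight $K_{vv}/2$ and is killed by $L_1^W$. The
conditions $\phi\circ L_0^W=\phi\circ L_1^W=0$ give
\begin{equation*}
 \phi\bigl(Y(\Psi_v,z)\xi\bigr)=c(\xi)\,z^{-K_{vv}/2-r},\qquad
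 (r-K_{vv}/2)\,c(\xi)=c(L_1^W\xi).
\end{equation*}
By induction on $r$, $c(\xi)=0$ for $r<K_{vv}/2$. So for every
$\xi\in M_\lambda^{\kappa-\delta_v}$, the series $\phi(Y(\Psi_v,z)\xi)$ has no
exponent greater than $-K_{vv}$.

Now let $\phi$ vanish on $M^{<k}$ and have polynomial $f\neq0$. Let $k_v>0$.
Choose for $\xi$ vectors whose top terms are the coefficients of
$H_{k-\delta_v}(x)e^{B(k-\delta_v)-\lambda}$. Only top terms contribute to
$\phi(Y(\Psi_v,z)\xi)$. By \eqref{eq:aa}, the bound on exponents applies to
\begin{equation*}
 z^{-(A^{-1}\lambda)_v}\prod(z-x_{u,j})^{K_{vu}}\,f(z,x).
\end{equation*}
Its greatest exponent is $\deg_vf-p_v-K_{vv}$. Hence $0\le\deg_vf\le p_v$.

It remains to check $p_v\geq0$ on the set $I_0=\{v:k_v=0\}$. For $v\in I_0$ we
have $(Ap)_v=\lambda_v-(Bk)_v\geq0$. Since $p\geq0$ outside $I_0$, the
principal submatrix of $A$ on $I_0$ sends $p|_{I_0}$ to a nonnegative vector.
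Its inverse has nonnegative entries, so $p|_{I_0}\geq0$.

\emph{Step 3: the lower bound.} Let $p\in\N^I$, and take $u\in\cW'$ with top
term in $P'(0)_p$. Let $\phi(\xi)$ be the coefficient of $\vac$ in $u_n\xi$.
The mode $u_n$ commutes with $W$, so $\phi\in\Omega^*$. Since
$Ap+Bk-\lambda=0$, all charges of $u_n\xi$ have negative height when
$\xi\in M^{<k}$. So $\phi$ vanishes on $M^{<k}$, and on $M^{\le k}$ it is
computed by top terms.

Let $u$ and $n$ vary. By \eqref{eq:ba}, whose first factor is invertible,
$\Phi_k$ contains all coefficients, with respect to the $y$'s, of
\begin{equation*}
 \prod_v\prod_{j=1}^{p_v}\prod_{i=1}^{k_v}(y_{v,j}-x_{v,i}).
\end{equation*}
Up to sign, these are the products of at most $p_v$ elementary symmetric
polynomials of each color $v$. They span the symmetric polynomials with
$\deg_vf\le p_v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:prod} the $W^\kappa$ are simple currents, and their
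characters add up to $Z(\gamma)$ by Proposition \ref{prop:W}. Theorem
\ref{thm:ferm} at $q=1$, together with \eqref{eq:hom}, is assertion (i). For
$\lambda=0$ the only solution is $p=k=0$, so these simple currents are distinct.

\emph{Proof of} (ii). Expand $1/f_v$ as a geometric series with leading term
$X_v^{-2}$:
\begin{equation*}
 \frac1{\prod_vf_v}=\pi^{-2}\sum_{p,k\in\N^I}J^kX^{-Ap-Bk}
 \prod_v\binom{p_v+k_v}{k_v}.
\end{equation*}
For $g\in\Z[G][X]$, let $\rho(g)\in\Z[G]$ be the coefficient of $\pi^{-1}$ in
$g/\prod_vf_v$. The expansion of $\prod_{u\ne v}f_u^{-1}$ has no negative power
of $X_v$. So $\rho$ kills the multiples of $f_v$ and descends to $\cR$.

The ring $\cR$ is spanned over $\Z[G]$ by the $X^\lambda$ with
$\lambda\in\{0,1\}^I$, because $X_v^2$ is the term of greatest height in
$f_v$. For two such exponents, $\rho(X^\lambda\cdot\pi X^{-\mu})$ equals $1$ if
$\lambda=\mu$ and $0$ if $\hgt\lambda<\hgt\mu$. Hence these monomials form a
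basis, and $\rho(gh)$ is a perfect pairing over $\Z[G]$. Let $\rho_0(g)\in\Z$
be the coefficient of the identity of $G$ in $\rho(g)$. Then $\rho_0(gh)$ is a
perfect pairing on $\cR$ over $\Z$.

Let $\tau(g)$ be the multiplicity of $W$ in the image of $g$ under
\eqref{eq:hom}. Assertion (i) and (R4) give two expressions for it:
\begin{equation}\label{eq:key}
 \rho_0(\pi g)=\tau(g)=\sum_i\SM_{0i}^2\,\chi_i(g).
\end{equation}
Consider the condition that $\tau(gh)=0$ for all $h\in\Z[G][X]$. By the left
side, it holds exactly when $\pi g=0$ in $\cR$. On the right side the weights
are positive, and distinct homomorphisms to $\C$ are linearly independent. So
the condition holds exactly when all $\chi_i(g)$ vanish, that is, when $g$
maps to zero in $K_0(W)$. This proves that $\cF$ embeds. The rest of (ii) is
in Theorem \ref{thm:prod}.

\emph{Proof of} (iii). By (ii), $\cF\otimes\C$ is a subalgebra of the algebra
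of functions on the finite set $\{\chi_i\}$. So it is reduced, and each of its
points is the restriction of some $\chi_i$. If $\zeta(\pi)\neq0$, then
$\cR\otimes\C$ and $\cF\otimes\C$ have the same local ring at $\zeta$. Thus
$\zeta$ is such a restriction, and it is a simple zero of the $f_v$.

After specializing $J$ to a character of $G$, $\rho$ is the global
Grothendieck residue of the $f_v$, since their leading terms are pure powers
\cite{CDS}. Apply \eqref{eq:key} to the idempotent of $\cR\otimes\C$ at
$\zeta$. This gives
\begin{equation*}
 \sum_{\chi_i|_{\cF}=\zeta}\SM_{0i}^2
 =\frac1{|G|}\,\zeta\Bigl(\frac{\pi}{\det(\partial f_v/\partial X_u)}\Bigr).
\end{equation*}
At $\zeta$ we have
$X_u\,\partial f_v/\partial X_u=X_v^2\bigl(t_vA_{vu}+(1-t_v)B_{vu}\bigr)$, and
$|G|=\det A$. So the right side is $1/D(\zeta)$.

By \eqref{eq:qdim}, $\chi_0$ restricts to $\zeta_+$. Suppose $\chi_i$ does too.
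We have $|\chi_i|\le\chi_0$ on irreducible modules, and each of them occurs in
some $X^\lambda$. Hence $\chi_i=\chi_0$.

\emph{Proof of} (iv). Under $\rho_0$, the dual lattice of $\cF$ is the
saturation of $\pi\cR$ in $\cR$. So $\cR/\pi\cR$ is torsion free exactly when
the pairing $\tau(gh)$ on $\cF$ is perfect. This is the case if
$\cF=K_0(W)$, since $\tau([R_i][R_j]^*)=\delta_{ij}$.

Conversely, suppose the pairing is perfect. Then $\cF$ is saturated in
$K_0(W)$. It consists of all classes on which any two $\chi_i$ with the same
restriction to $\cF$ agree. As $\chi_i(g^*)=\overline{\chi_i(g)}$, it is closed
under duality. So $\cF$ is a unimodular sublattice of $K_0(W)$ for the form
$\tau(gh^*)$, hence an orthogonal summand. Each $[R_i]$ has norm one, so it
lies in $\cF$ or in its complement. It is not orthogonal to all $X^\lambda$,
so it lies in $\cF$. This completes the proof of Theorem \ref{thm:main}.
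\qed

\begin{thebibliography}{99}

\bibitem{CKLW} S.~Carpi, Y.~Kawahigashi, R.~Longo and M.~Weiner, \emph{From
vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc.
254 (2018).

\bibitem{CDS} E.~Cattani, A.~Dickenstein and B.~Sturmfels, \emph{Computing
multidimensional residues}, Progr. Math. 143, Birkh\"auser, 1996.

\bibitem{CNV} S.~Cecotti, A.~Neitzke and C.~Vafa, \emph{R-twisting and 4d/2d
correspondences}, arXiv:1006.3435.

\bibitem{CF} I.~Cherednik and B.~Feigin, \emph{Rogers--Ramanujan type
identities and Nil-DAHA}, Adv. Math. 248 (2013); arXiv:1209.1978.

\bibitem{DJX} C.~Dong, X.~Jiao and F.~Xu, \emph{Quantum dimensions and quantum
Galois theory}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{DL} C.~Dong and J.~Lepowsky, \emph{Generalized vertex algebras and
relative vertex operators}, Progr. Math. 112, Birkh\"auser, 1993.

\bibitem{DLin} C.~Dong and X.~Lin, \emph{Unitary vertex operator algebras},
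J. Algebra 397 (2014).

\bibitem{DM} C.~Dong and G.~Mason, \emph{On quantum Galois theory}, Duke
Math. J. 86 (1997).

\bibitem{DMZ} C.~Dong, G.~Mason and Y.~Zhu, \emph{Discrete series of the
Virasoro algebra and the moonshine module}, Proc. Sympos. Pure Math. 56 (1994).

\bibitem{DHS} G.~Dunne, I.~Halliday and P.~Suranyi, \emph{Bosonization of
parafermionic conformal field theories}, Nuclear Phys. B 325 (1989).

\bibitem{FJKLM} B.~Feigin, M.~Jimbo, R.~Kedem, S.~Loktev and T.~Miwa,
\emph{Spaces of coinvariants and fusion product I}, Duke Math. J. 125 (2004).

\bibitem{FL} B.~Feigin and S.~Loktev, \emph{On generalized Kostka polynomials
and the quantum Verlinde rule}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem{GP} P.~Galashin and P.~Pylyavskyy, \emph{The classification of
Zamolodchikov periodic quivers}, Amer. J. Math. 141 (2019).

\bibitem{GKS} D.~Gang, H.~Kim and S.~Stubbs, \emph{Three-dimensional
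topological field theories and nonunitary minimal models}, Phys. Rev. Lett.
132 (2024).

\bibitem{HKOTY} G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi and Y.~Yamada,
\emph{Remarks on fermionic formula}, Contemp. Math. 248 (1999).

\bibitem{Hu} Y.-Z.~Huang, \emph{Vertex operator algebras and the Verlinde
conjecture}, and \emph{Rigidity and modularity of vertex tensor categories},
Commun. Contemp. Math. 10 (2008).

\bibitem{IT} T.~Ishibashi and Y.~Terashima, \emph{Index for a mutation loop},
arXiv:2610.18940.

\bibitem{JL} C.~Jiang and Z.~Lin, \emph{Tensor decomposition, parafermions,
level-rank duality, and reciprocity law for vertex operator algebras}, Trans.
Amer. Math. Soc. 375 (2022).

\bibitem{KT} A.~Kato and Y.~Terashima, \emph{Quiver mutation loops and
partition $q$-series}, Comm. Math. Phys. 336 (2015).

\bibitem{Ka} K.~Kawasetsu, \emph{The free generalized vertex algebras and
generalized principal subspaces}, arXiv:1502.05276.

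\bibitem{KNS} A.~Kuniba, T.~Nakanishi and J.~Suzuki, \emph{T-systems and
Y-systems in integrable systems}, J. Phys. A 44 (2011).

\bibitem{Le} C.-h.~Lee, \emph{Positivity and periodicity of $Q$-systems in the
WZW fusion ring}, arXiv:1302.1467.

\bibitem{LLP} C.-h.~Lee, J.-R.~Li and E.~Park, \emph{Verlinde rings and cluster
algebras arising from quantum affine algebras}, arXiv:2412.14601.

\bibitem{Mc} R.~McRae, \emph{On rationality for $C_2$-cofinite vertex operator
algebras}, arXiv:2108.01898.

\bibitem{Mi} M.~Miyamoto, \emph{$C_2$-cofiniteness of cyclic-orbifold models},
Comm. Math. Phys. 335 (2015).

\bibitem{St} J.~Stembridge, \emph{Admissible $W$-graphs and commuting Cartan
matrices}, Adv. in Appl. Math. 44 (2010).

\bibitem{SF} A.~Stoyanovsky and B.~Feigin, \emph{Functional models for
representations of current algebras and semi-infinite Schubert cells}, Funct.
Anal. Appl. 28 (1994).

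\bibitem{VZ} M.~Vlasenko and S.~Zwegers, \emph{Nahm's conjecture: asymptotic
computations and counterexamples}, Commun. Number Theory Phys. 5 (2011).

\bibitem{Rat1} \emph{The landscape of rational conformal field theories II:
constructing VOAs}, preprint, arXiv:2612.49655.

\bibitem{Rat2} \emph{The equivalence of rationality and $C_2$-cofiniteness for
unitary vertex operator algebras}, preprint, arXiv:2612.44915.

\end{thebibliography}

\end{document}
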